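\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\tO}{\tilde{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tw}{\tilde{w}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}

\title{Network Unreliability in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Karger (STOC 1995) showed that network unreliability, the probability that independent edge failures disconnect a graph, can be approximated in polynomial time. A long sequence of improvements brought the cost of a $(1\pm\eps)$-approximation down to $m^{1+o(1)}\eps^{-2}+\tO(n^{1.5}\eps^{-3})$ (Cen, He, Li, and Panigrahi, SODA 2024), and then to $m^{1+o(1)}\eps^{-O(1)}$ (Cen, Li, and Panigrahi, STOC 2025). The latter work asked whether the subpolynomial overhead can be made polylogarithmic. We answer this question with an algorithm that runs in $\tO(m+n\eps^{-2})$ time. It allows a different failure probability on every edge, and it computes no maximum flows.

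The main ingredient is a packing of spanning trees whose edges carry a prescribed logarithmic sequence of weights. The packing bounds the failure probability of every cut from above, and the bound is tight enough for exact rejection sampling when the unreliability is at most $1/n$. For larger unreliability, we run recursive contraction on a small pool of random forests and control its cost by a differential inequality. Both estimators are unbiased.
\end{abstract}

\section{Introduction}
\label{sec:intro}

An instance of the network unreliability problem is an undirected graph $G=(V,E)$ with $n$ vertices and $m$ edges, in which each edge $e$ fails independently with a given probability $p_e$. The task is to compute the probability $u$ that the surviving edges do not connect $V$. Most of the literature treats the \emph{uniform} case, where all $p_e$ are equal. Exact computation is $\mathsf{\#P}$-hard even then~\cite{Valiant79}, so one asks for a $(1\pm\eps)$-approximation that is correct with high probability (whp).\footnote{We write whp for probability $1-n^{-d}$, where the constant $d$ can be chosen freely. The notation $\tO(\cdot)$ hides factors polylogarithmic in $n$. These factors do not depend on $\eps$ or on the $p_e$.}

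Karger~\cite{Karger99} gave the first fully polynomial randomized approximation scheme. For fixed $\eps$ it takes $\tO(mn^4)$ time, using Monte Carlo simulation when $u$ is large and an enumeration of the near-minimum cuts when $u$ is small. Harris and Srinivasan~\cite{HarrisS18} refined this approach to $n^{3+o(1)}$ time. Karger~\cite{Karger16,Karger17,Karger20} then developed unbiased estimators based on random contraction, ending with a running time of $\tO(n^2\eps^{-2})$, and conjectured that essentially linear time is possible.

Cen, He, Li, and Panigrahi~\cite{CHLP24} obtained the first subquadratic bound, $m^{1+o(1)}\eps^{-2}+\tO(n^{1.5}\eps^{-3})$, by sampling cuts from a packing of spanning trees. Cen, Li, and Panigrahi~\cite{CLP25} improved it to $m^{1+o(1)}\eps^{-O(1)}$ using the ideal tree packings of Thorup~\cite{Thorup08}. This was the best bound known for graphs. (For hypergraphs, Zheng~\cite{Zheng26} recently gave a polynomial-time scheme.)

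Three gaps remained. First, the factor $m^{o(1)}$ in~\cite{CLP25} comes both from maximum flow computations and from the variance of the estimator, and the authors ask whether it can be made polylogarithmic. Second, the estimators in~\cite{CHLP24,CLP25} are biased, and neither bound attains the $\eps^{-2}$ dependence of Karger's algorithm. Third, both bounds are for the uniform case. As noted in~\cite{CHLP24}, unequal probabilities can be simulated by parallel edges, but this inflates $m$.

\subsection{Our Contribution}

We close all three gaps.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given a graph with arbitrary edge failure probabilities $p_e\in[0,1]$ and any $\eps\in(0,1)$, outputs a $(1\pm\eps)$-approximation to $u$ whp in $\tO(m+n\eps^{-2})$ time.
\end{theorem}

This is within a polylogarithmic factor of the time needed to read the input whenever $\eps=\Omega(\sqrt{n/m})$, and in particular for every constant $\eps$. The theorem is a consequence of the following estimator. The \emph{relative variance} of a random variable $X$ is $\E[X^2]/\E[X]^2-1$.

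\begin{theorem}\label{thm:estimator}
There is an $\tO(m)$-time preprocessing algorithm that succeeds with probability at least $0.9$. After it succeeds, one can draw independent samples of an unbiased estimator of $u$ with relative variance at most $1$, in $\tO(n)$ expected time per sample.
\end{theorem}

We count arithmetic operations, comparisons, exponentials, logarithms, and uniform draws from $[0,1]$ at unit cost. We have not tried to optimize the constants or the powers of $\log n$, and both are large.

\subsection{Our Techniques}

Give edge $e$ the weight $w_e=\ln(1/p_e)$, so that all edges of a cut $C$ fail with probability $\ee^{-w(C)}$. Let $z=\sum_C\ee^{-w(C)}$ be the expected number of failed cuts. We keep the outline of~\cite{CHLP24,CLP25}: reliable graphs are handled by sampling cuts from spanning trees, and the others by recursive contraction. As in~\cite{CLP25}, the dividing line is $u\approx 1/n$. Both parts are implemented differently here.

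Consider first the reliable case, where $z=O(u)=O(1/n)$. Suppose we have spanning trees $T_i$ with edge weights $\pi_i$ whose average is at most $w$. By averaging, every cut $C$ has some tree with
\[
\ee^{-w(C)}\le\prod_{e\in C\cap T_i}\ee^{-\pi_i(e)}.
\]
The right-hand side is a product measure on sets of tree edges, so it is easy to sample. A product of this form also guides the algorithm of~\cite{CLP25}, where the weights come from an ideal packing and one has to bound the effect of a cut being spread unevenly over the trees. (The same convexity underlies the tree-reweighted bounds of~\cite{WJW05}.) We use the product only as an upper bound for rejection sampling, so a single good tree per cut is enough.

We also do not need an ideal packing. We show that every tree can be given essentially the same list of weights, namely $\frac12\ln\frac{j}{2z}$ for $j=1,\dots,n-1$, and that such a packing can be found by polylogarithmically many minimum spanning tree computations. For these weights, $\mu=\sum_{e\in T_i}\ee^{-\pi_i(e)}$ is $O(\sqrt{nz})=O(1)$. Hence the sets of three or more tree edges have total mass $O(\mu^3)=O(nz)$. Cuts with one or two tree edges are covered by a standard minimum cut subroutine, again with mass $O(nz)$. So $\tO(n)$ trials, each taking polylogarithmic time, produce a cut with probability exactly $\ee^{-w(C)}/z$. One simulation of the other edges then converts an estimate of $z$ into an unbiased estimate of $u$.

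Now suppose $u\ge 1/n$. Let the surviving edges arrive at random during the time interval $[0,1]$, and contract them as they arrive. We prove that the expected size of the contracted graph at time $t$ is $\tO(u^{1-\sqrt{1-t}}\,n^{\sqrt{1-t}})$, where a single vertex counts as size zero. To keep the variance small, the process should have branched into about $u^{-t}$ copies by time $t$. The product of these two quantities is $\tO(n)$ for every $t$. Because the size bound holds for the whole process, we can fix the branching rate in advance, and no node of the recursion needs to compute anything about the cuts of its graph. Finally, all branches draw their edges from one pool of $O(\log^2 n)$ random forests. This makes the work at a node proportional to its number of vertices, up to logarithms, and it costs only a constant factor in the second moment.

\subsection{Overall Algorithm and Paper Organization}
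\label{sec:overall}

Section~\ref{sec:prelim} reduces the input to a simple connected graph with $0<p_e<1$, and collects the tools we use. The algorithm then has two components.

\begin{itemize}
\item For reliable graphs, we use importance sampling on a weighted tree packing (Section~\ref{sec:importance}).

\begin{restatable}{lemma}{importance}\label{lem:importance}
Suppose $u\le 1/n$. After $\tO(m)$ preprocessing time, which succeeds whp, an unbiased estimator of $u$ with relative variance $\tO(1)$ can be sampled in $\tO(n)$ expected time.
\end{restatable}

\item For the remaining graphs, we use recursive contraction with a guess $\gamma$ for $u$ (Section~\ref{sec:contraction}).

\begin{restatable}{lemma}{contract}\label{lem:contract}
Let $\gamma\in[\frac1{16n},\frac1{16}]$ be a power of two. After $\tO(m)$ preprocessing time, a nonnegative unbiased estimator $X_\gamma$ of $u$ can be sampled. If $u\le16\gamma$, a sample takes $\tO(n)$ expected time. If $\gamma\le u\le16\gamma$, the relative variance is $O(\log n)$.
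\end{restatable}
\end{itemize}

Both theorems follow from these lemmas. The only remaining issue is to find out which case we are in.

\begin{proof}[Proof of Theorem~\ref{thm:estimator}]
Try $\gamma=\frac1{16},\frac1{32},\dots$ in turn. We maintain the invariant $u\le16\gamma$, which holds at the start. For the current guess, let $\hat u$ be the median of $O(\log n)$ averages of $O(\log n)$ samples of $X_\gamma$, and accept the guess if $\hat u\ge4\gamma$.

If $u<\gamma$, each average reaches $4\gamma$ with probability at most $1/4$ by Markov's inequality, so we reject whp. If $8\gamma\le u\le16\gamma$, then $\hat u\ge u/2$ whp by Lemma~\ref{lem:contract} and Chebyshev's inequality, so we accept. Thus, whp, an accepted guess satisfies $\gamma\le u\le16\gamma$, and we use $X_\gamma$ as the estimator. A rejected guess satisfies $u<8\gamma$, which preserves the invariant. If the first guess with $\gamma\le\frac1{8n}$ is also rejected, then $u<1/n$, and we use Lemma~\ref{lem:importance}.

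The expected time spent while the invariant holds is $\tO(m)$. We declare failure if this bound is exceeded by a factor of $100$. In either case, averaging $\tO(1)$ samples reduces the relative variance to $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run the preprocessing of Theorem~\ref{thm:estimator}, and average $\lceil20\eps^{-2}\rceil$ samples. Abort if the sampling exceeds $20$ times its expected time bound. By the inequalities of Chebyshev and Markov, this gives a $(1\pm\eps)$-approximation with probability at least $0.8$. Return the median of $O(\log n)$ independent runs.
\end{proof}

\section{Preliminaries}
\label{sec:prelim}

\paragraph{Weights and Arrival Times.}
Contract the edges with $p_e=0$, delete the edges with $p_e=1$ and all loops, and merge parallel edges by multiplying their failure probabilities. This takes linear time and preserves $u$. If the result is disconnected, then $u=1$. If it has a bounded number of vertices, we compute $u$ by enumeration. So we assume that $G$ is simple and connected, that $n$ exceeds a sufficiently large absolute constant, and that $w_e=\ln(1/p_e)\in(0,\infty)$. In particular, $n-1\le m\le n^2$.

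A \emph{cut} is the set of edges crossing a bipartition of $V$, and $\lambda$ is the minimum weight of a cut. We write $d(A)$ for the weight of the edges leaving a vertex set $A$, and $w(A,B)$ for the weight between disjoint sets $A$ and $B$.

Let each edge $e$ \emph{arrive} at the points of an independent Poisson process of rate $w_e$. Let $G_t$ be the graph of the edges that have arrived by time $t$, and let $c_t$ be its number of components. Edge $e$ is missing from $G_1$ with probability $p_e$, so $u=\Pr[c_1\ge2]$. A cut \emph{fails} if none of its edges is in $G_1$. The number of failed cuts is $N=2^{c_1-1}-1$, and therefore
\begin{equation}\label{eq:basic}
\ee^{-\lambda}\le u\le z=\E[N]=\sum_C\ee^{-w(C)},
\qquad
\E[N^2]=\sum_{C,C'}\ee^{-w(C\cup C')}.
\end{equation}

\paragraph{Phase Transition.}
When $u$ is small, few cuts fail simultaneously.

\begin{lemma}\label{lem:phase}
If $u\le n^{-1/4}$, then $\E[N^2]=O(u)$. In particular, $z=O(u)$.
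\end{lemma}

For uniform probabilities, this follows from Karger's phase transition theorem~\cite{Karger20}, which covers a wider range of $u$; see~\cite[Lemma 2.1]{CHLP24}. Appendix~\ref{app:phase} gives a direct proof for arbitrary weights.

\paragraph{Random Contraction and Sparsification.}
The next bound goes back to Lomonosov and Polesskii~\cite{LP72}; see also~\cite{Karger99}. Its proof is in Appendix~\ref{app:lp}.

\begin{lemma}\label{lem:lp}
In any weighted graph with $n$ vertices whose cuts all have weight at least $\lambda$, we have $\Pr[c_t\ge k]\le\binom nk\ee^{-k\lambda t/2}$ for all $k\ge2$ and $t\ge0$.
\end{lemma}

We use Karger's sampling theorem in the following form.

\begin{lemma}[\cite{Karger99sparsify}]\label{lem:sparsify}
Let $\delta\in(0,1)$, and give the edges of a multigraph independent random weights in $[0,\eta]$. If every cut has expected weight at least a sufficiently large constant times $\eta\delta^{-2}\ln n$, then whp every cut has weight within a factor $1\pm\delta$ of its expectation.
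\end{lemma}

\paragraph{Two-Stage Simulation.}
We need to sample the components of $G_1$ without looking at every edge. The next lemma is derived in Appendix~\ref{app:split} from the edge strength estimates of Bencz\'ur and Karger~\cite{BK15}. Earlier reliability algorithms contract the highly connected parts of the graph and accept a small error~\cite{CLP25,FGZ26}. We keep these parts, so that the simulation is exact.

\begin{lemma}\label{lem:split}
Given $\kappa>0$, we can in $\tO(m)$ time write $w=w'+w''$, with $w',w''\ge0$ and $\sum_ew'_e=O(\kappa n)$, so that the following holds. Let edges arrive at rates $w'$ until time $1$, and let $\cB$ be the event that some edge with $w''_e>0$ has its ends in different components. Then $\Pr[\cB]\le n^2\ee^{-\kappa}$.
\end{lemma}

The \emph{two-stage simulation} first generates the arrivals at rates $w'$. Their number is Poisson with mean $O(\kappa n)$, and each one is located by binary search in a table of prefix sums. It then tests $\cB$ by checking the edges of a precomputed spanning forest of $\{e:w''_e>0\}$. If $\cB$ does not occur, arrivals at rates $w''$ cannot change the components, and we stop. Otherwise, we sample which edges arrive at rates $w''$, in $O(m)$ time. For $\kappa=\Theta(\log n)$, the first stage takes $\tO(n)$ expected time.

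\section{Importance Sampling on a Weighted Tree Packing}
\label{sec:importance}

This section handles the reliable case.

\importance*

Throughout the section, $z=O(u)=O(1/n)$ by Lemma~\ref{lem:phase}, and $\lambda\ge\ln n$ by~\eqref{eq:basic}. We compute $\lambda$ whp in $\tO(m)$ time by Karger's minimum cut algorithm~\cite{Karger00}. The algorithm does not need to know $z$.

\subsection{Packing Weighted Spanning Trees}

For a partition $\cP$ of $V$, let $w(\cP)$ be the weight of the edges between different parts. The following convexity argument also appears in~\cite{CLP25}.

\begin{lemma}\label{lem:partition}
Every partition $\cP$ into $k\ge2$ parts satisfies $w(\cP)\ge\frac k2\ln\frac k{2z}$.
\end{lemma}
\begin{proof}
Each cut has two sides, so $2z\ge\sum_{A\in\cP}\ee^{-d(A)}\ge k\,\ee^{-2w(\cP)/k}$.
\end{proof}

These inequalities are all that we need in order to pack the trees.

\begin{lemma}\label{lem:packing}
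In $\tO(m)$ time we can compute $R=\tO(1)$ spanning trees $T_1,\dots,T_R$ of $G$, and numbers $x_i(e)>0$ for $e\in T_i$, such that the following hold whp.
\begin{enumerate}
\item For every cut $C$, there is an index $i$ with $\ee^{-w(C)}\le\prod_{e\in C\cap T_i}x_i(e)$.
\item For every $i$, the sum $\mu_i=\sum_{e\in T_i}x_i(e)$ is $O((nz)^{1/3})$. In particular, $\mu_i=O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta=1/\ln n$.

\medskip\noindent\textbf{Step 1: Sparsification.}
Take $\eta=\Theta(\lambda/\log^3n)$ small enough for Lemma~\ref{lem:sparsify}. Replace each weight $w_e<\eta$ by $\eta$ with probability $w_e/\eta$, and by $0$ otherwise. Leave the other weights unchanged; for the analysis, view such an edge as parallel edges with fixed weights at most $\eta$. Finally, divide all weights by $1-\delta$ and discard the edges of weight zero. Whp, the resulting weights $\tw$ satisfy
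\[
w(C)\le\tw(C)\le(1+3\delta)\,w(C)\quad\text{for every cut $C$}.
\]
Hence the remaining graph is connected, and $\tw(\cP)\ge w(\cP)$ for every partition. Every remaining edge has $\tw_e\ge\eta$.

\medskip\noindent\textbf{Step 2: One weighted tree.}
Suppose we are given positive lengths $y_e$ on the remaining edges. Compute a minimum spanning tree $T$, and list its edges as $e_1,\dots,e_{n-1}$ in nonincreasing order of length. Set
\[
\pi(e_j)=a+\tfrac12\ln j,
\]
and $\pi(e)=0$ outside $T$. Here $a$ is the largest number not exceeding $\lambda$ for which
\begin{equation}\label{eq:oracle}
\sum_ey_e\,\pi(e)\le\sum_ey_e\,\tw_e.
\end{equation}
It is found by solving one linear equation.

We claim that $a\ge a_0:=\frac12\ln\frac1{2z}$. Note that $0\le a_0\le\lambda$, since $\ee^{-\lambda}\le z\le\frac12$. For $\theta\ge0$, let $\cP_\theta$ be the partition into components of the edges of length at most $\theta$, and let $k$ be its number of parts. As $T$ is a minimum spanning tree, its edges of length greater than $\theta$ are exactly $e_1,\dots,e_{k-1}$. If $k\ge2$, Lemma~\ref{lem:partition} gives
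\[
\sum_{j:\,y_{e_j}>\theta}\Big(a_0+\tfrac12\ln j\Big)
=\frac12\sum_{j=1}^{k-1}\ln\frac j{2z}
\le\frac k2\ln\frac k{2z}
\le\tw(\cP_\theta)
\le\sum_{e:\,y_e>\theta}\tw_e.
\]
The inequality between the first and last terms is trivial when $k=1$. Integrating it over $\theta\ge0$ shows that $a_0$ satisfies~\eqref{eq:oracle}, which proves the claim. Since $\lambda\ge\ln n$, we also have $0\le\pi(e)\le2\lambda$.

\medskip\noindent\textbf{Step 3: Packing the trees.}
We use multiplicative weights in the standard way~\cite{PST95}. Let
\[
\rho=2\lambda/\eta=O(\log^3n),\qquad R=\lceil\rho\,\delta^{-2}\ln m\rceil.
\]
Start with loads $\ell_e=0$. In round $i=1,\dots,R$, apply Step 2 to the lengths $y_e=\ee^{\delta\ell_e/\rho}/\tw_e$ to obtain $(T_i,\pi_i)$, and add $\pi_i(e)/\tw_e\in[0,\rho]$ to $\ell_e$. Each round takes $\tO(m)$ time.

Consider the potential $\Phi=\sum_e\ee^{\delta\ell_e/\rho}=\sum_ey_e\tw_e$, which is at most $m$ initially. We have $\ee^s\le1+(1+\delta)s$ for $0\le s\le\delta$. So a round increases $\Phi$ by at most $(1+\delta)\frac\delta\rho\sum_ey_e\pi_i(e)$, which is at most $(1+\delta)\frac\delta\rho\,\Phi$ by~\eqref{eq:oracle}. At the end, therefore,
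\[
\frac{\delta\ell_e}\rho\le\ln m+R(1+\delta)\frac\delta\rho,
\qquad\text{and so}\qquad
\ell_e\le(1+2\delta)R.
\]
Put $\beta=1-6\delta$. For every cut $C$,
\[
\frac1R\sum_{i=1}^R\pi_i(C)\le(1+2\delta)\,\tw(C)\le(1+2\delta)(1+3\delta)\,w(C)\le\frac{w(C)}\beta.
\]
Thus $\beta\pi_i(C)\le w(C)$ for some $i$, and the first property holds with $x_i(e)=\ee^{-\beta\pi_i(e)}$.

For the second property, the bound $a\ge a_0$ gives
\[
\mu_i\le\sum_{j=1}^{n-1}\Big(\frac{2z}j\Big)^{\beta/2}
\le2n\Big(\frac{2z}n\Big)^{\beta/2}
=2n^{6\delta}(2nz)^{\beta/2}.
\]
This is $O((nz)^{1/3})$, because $n^{6\delta}=\ee^6$, $\frac23\le\beta\le1$, and $nz=O(1)$.
\end{proof}

From now on we assume that the conclusions of Lemma~\ref{lem:packing} hold.

\subsection{Algorithm for Sampling a Cut}

Let $T$ be a spanning tree. For a nonempty set $F\subseteq T$, let $C_T(F)$ be the unique cut whose intersection with $T$ is $F$. Every cut has this form.

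The products in Lemma~\ref{lem:packing} have too much total mass on sets of one or two edges. For these sets we use the following subroutine of near-linear minimum cut algorithms~\cite{Karger00,BLS20}, whose proof is recalled in Appendix~\ref{app:rows}.

\begin{lemma}\label{lem:rows}
The numbers $\lambda_T(e)=\min_{f\in T}w(C_T(\{e,f\}))$, where $f=e$ is allowed, can be computed for all $e\in T$ in $\tO(m)$ total time.
\end{lemma}

Put $r_i(e)=\ee^{-\lambda_{T_i}(e)}$ for $e\in T_i$, and define
\[
Q_i(C)=
\begin{cases}
\sum_{e\in C\cap T_i}r_i(e)&\text{if }|C\cap T_i|\le2,\\[2pt]
\prod_{e\in C\cap T_i}x_i(e)&\text{if }|C\cap T_i|\ge3,
\end{cases}
\qquad\quad
Q(C)=\sum_{i=1}^RQ_i(C).
\]
The corresponding normalizing constants are
\[
Z'_i=(n-1)\sum_{e\in T_i}r_i(e),\qquad
Z''_i=\sum_{j\ge3}\frac{\mu_i^j}{j!},\qquad
Z=\sum_{i=1}^R(Z'_i+Z''_i).
\]

\begin{lemma}\label{lem:envelope}
Every cut satisfies $Q(C)\ge\ee^{-w(C)}$. Moreover, $Z=\tO(nz)$.
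\end{lemma}
\begin{proof}
Given $C$, take the index $i$ provided by Lemma~\ref{lem:packing}. If $|C\cap T_i|\ge3$, that lemma gives $Q_i(C)\ge\ee^{-w(C)}$. Otherwise, every $e\in C\cap T_i$ has $\lambda_{T_i}(e)\le w(C)$, with the same conclusion.

Each $r_i(e)$ is the failure probability of a cut that contains $e$ and at most one other edge of $T_i$. A cut can play this role for at most two edges, so $\sum_er_i(e)\le2z$ and $Z'_i\le2nz$. Finally, $Z''_i\le\mu_i^3\ee^{\mu_i}=O(nz)$.
\end{proof}

A \emph{trial} proceeds as follows.
\begin{enumerate}
\item Choose one of the $2R$ terms $Z'_i,Z''_i$ with probability proportional to its value.
\item If the term is $Z'_i$, draw $e\in T_i$ with probability proportional to $r_i(e)$, draw $f\in T_i$ uniformly, and let $F=\{e,f\}$.
\item If the term is $Z''_i$, draw an integer $j\ge3$ with probability proportional to $\mu_i^j/j!$. Then draw $j$ independent edges of $T_i$ from the distribution $x_i/\mu_i$. Reject if two of them coincide, and otherwise let $F$ be the set of these edges.
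\item Accept the cut $C=C_{T_i}(F)$ with probability $\ee^{-w(C)}/Q(C)$, and reject otherwise.
\end{enumerate}

\begin{lemma}\label{lem:trial}
A trial accepts each cut $C$ with probability exactly $\ee^{-w(C)}/Z$.
\end{lemma}
\begin{proof}
A given set $F\subseteq T_i$ of one or two edges is produced from tree $i$ with probability $\sum_{e\in F}r_i(e)/Z$. A given set of $j\ge3$ edges is produced from tree $i$ with probability
\[
\frac1Z\cdot\frac{\mu_i^j}{j!}\cdot j!\prod_{e\in F}\frac{x_i(e)}{\mu_i}=\frac1Z\prod_{e\in F}x_i(e).
\]
So $C$ reaches the last step with probability $Q(C)/Z$. The acceptance probability in that step is at most $1$ by Lemma~\ref{lem:envelope}.
\end{proof}

\subsection{Running Time of a Trial}

A cut is represented by its set $F$ of tree edges. We evaluate it with a weighted version of the range query method of~\cite{CHLP24}.

\begin{lemma}\label{lem:range}
Let $T$ be a tree on $V$, and let $G'$ be any weighted graph on $V$ with $O(m)$ edges. After $\tO(m)$ preprocessing time, for any nonempty $F\subseteq T$, the weight in $G'$ of the bipartition defined by $F$ can be computed in $\tO(|F|^2)$ time.
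\end{lemma}
\begin{proof}
Root $T$ and number its vertices in preorder. The vertices below a tree edge form an interval. The side of a vertex is the parity of the number of edges of $F$ above it, so each side is a union of $O(|F|)$ intervals. Store every edge of $G'$ as a weighted point in the plane, with the numbers of its ends as coordinates. The answer is a sum over $O(|F|^2)$ rectangles, and a range tree~\cite{Lueker78} evaluates each of them in $\tO(1)$ time.
\end{proof}

\begin{lemma}\label{lem:trialtime}
After $\tO(m)$ preprocessing time, a trial takes $\tO(1)$ expected time.
\end{lemma}
\begin{proof}
Edges are drawn by binary search in tables of prefix sums. The integer $j$ is drawn by inversion in $O(j)$ time. Its distribution satisfies $\Pr[j=3+h]\le\mu_i^h/h!$ with $\mu_i=O(1)$, so $\E[j^2]=O(1)$.

To find $Q(C)$, we need the sums of $1$, of $r_{i'}(e)$, and of $\ln(1/x_{i'}(e))$ over $e\in C\cap T_{i'}$, for every $i'$. Each sum is the weight of a bipartition in a weighted copy of $T_{i'}$. So we build the structure of Lemma~\ref{lem:range} for each tree $T_i$, taking as $G'$ the graph $G$ and each of these $3R$ weighted trees. Then $w(C)$ and $Q(C)$ are obtained from $3R+1$ queries.
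\end{proof}

\subsection{Unbiased Estimator for $u$}

It remains to account for outcomes in which several cuts fail. We do so with the coverage estimator of Karp, Luby, and Madras~\cite{KLM89}, which was applied to unreliability in~\cite{Karger99}.

\begin{proof}[Proof of Lemma~\ref{lem:importance}]
A trial accepts with probability $z/Z$. Run $n$ trials, and let $\hat z$ be $Z$ times the fraction that accept. Then $\E[\hat z]=z$, and the relative variance of $\hat z$ is at most $Z/(nz)=\tO(1)$.

Independently, run trials until one accepts. This takes $\tO(Z/z)=\tO(n)$ expected time, and it gives each cut $C$ with probability $\ee^{-w(C)}/z$. Compute the two sides of $C$ in $O(n)$ time. Now consider the experiment that generates the arrivals up to time $1$ and discards those on edges of $C$. This conditions the arrivals on the failure of $C$. Write $\Pr^*$ and $\E^*$ for the resulting distribution, averaged over $C$. For every outcome $\omega$ of the arrival counts,
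\begin{equation}\label{eq:planted}
{\Pr}^*[\omega]=\sum_{C\text{ fails in }\omega}\frac{\ee^{-w(C)}}z\cdot\frac{\Pr[\omega]}{\ee^{-w(C)}}=\frac{N(\omega)}z\Pr[\omega].
\end{equation}
In particular, $\E^*[1/N]=u/z$. We use this to construct a variable $Y$ with $\E[Y]=u/z$ and $\E[Y^2]=O(1)$, in $\tO(n)$ expected time.

\medskip\noindent\textbf{Case 1: $\lambda\le10\ln n$.}
Run the experiment by the two-stage simulation with $\kappa=16\ln n$, and set $Y=1/N$. Equation~\eqref{eq:planted} remains valid when $\omega$ records the two stages separately. By the Cauchy--Schwarz inequality, Lemmas~\ref{lem:phase} and~\ref{lem:split}, and $z\ge n^{-10}$, the second stage is needed with probability
\[
{\Pr}^*[\cB]=\frac{\E[N\one_\cB]}z\le\frac{\sqrt{\E[N^2]\Pr[\cB]}}z=O\Big(\sqrt{n^{-14}/z}\Big)=O(n^{-2}).
\]
Since $m\le n^2$, the expected time is $\tO(n)$.

\medskip\noindent\textbf{Case 2: $\lambda>10\ln n$.}
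Here a second failed cut is rare. By~\eqref{eq:planted}, Lemma~\ref{lem:lp}, and $z\ge\ee^{-\lambda}$,
\[
{\Pr}^*[N>1]\le\ee^{\lambda}\sum_{k\ge3}2^k\Pr[c_1\ge k]\le\ee^\lambda\sum_{k\ge3}\big(2n\,\ee^{-\lambda/2}\big)^k=O(n^3\ee^{-\lambda/2})=O(n^{-2}).
\]
With probability $1-n^{-2}$, set $Y=1$. Otherwise, run the experiment directly in $O(m)$ time and set $Y=1-n^2(1-1/N)$, which may be negative. Then $\E[Y]=\E^*[1/N]=u/z$, and
\[
\E[Y^2]\le1+n^{-2}\cdot n^4\,{\Pr}^*[N>1]=O(1).
\]

In both cases we output $X=\hat zY$. By independence, $\E[X]=u$ and $\E[X^2]=\tO(z^2)=\tO(u^2)$.
\end{proof}

\section{Recursive Contraction}
\label{sec:contraction}

We now turn to the graphs with $u=\Omega(1/n)$.

\contract*

\subsection{Description of the Algorithm}

The algorithm is a form of recursive contraction~\cite{KS96,Karger17,Karger20} with a fixed branching rate. Its depth is
\[
L=\begin{cases}2\log_2(1/\gamma)&\text{if }\gamma\ge n^{-1/3},\\ \log_2(1/\gamma)&\text{otherwise.}\end{cases}
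\]
To produce one sample, we do the following.
\begin{enumerate}
\item Draw $L^2$ independent forests $F_{j,a}$, for $j,a\in\{1,\dots,L\}$. The components of each forest are distributed as the components of $G_{1/L}$.
\item Take a complete binary tree of depth $L$. Each node at depth $j\ge1$ picks an independent uniform label $a\in\{1,\dots,L\}$, and thereby selects the forest $F_{j,a}$. The \emph{graph of a node} is the union of the forests selected on its path from the root.
\item Output the fraction $X_\gamma$ of the leaves whose graph is disconnected.
\end{enumerate}
For any fixed labels, the forests on a path from the root are independent. So the components of a node at depth $j$ are distributed as those of $G_{j/L}$. Taking $j=L$ shows that $\E[X_\gamma]=u$.

\subsection{Shrinkage of the Graph}

Call a component of $G_t$ \emph{proper} if it is not $V$. Let
\[
\phi(t)=\E\big[c_t\,\one\{c_t\ge2\}\big]
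\]
be the expected number of proper components. The idea is that a component of small degree has a good chance of staying isolated until time $1$, so there cannot be many of them. Components of large degree, in turn, merge quickly. This subsection does not use Lemma~\ref{lem:phase}.

\begin{lemma}\label{lem:light}
Suppose $u\le1/6$. For all $t\in[0,1]$ and $D\ge0$,
\[
\E\Big[\sum_A\ee^{-(1-t)d(A)}\Big]\le2(1+D)\,u,
\]
where $A$ ranges over the proper components of $G_t$ with $d(A)\le D$.
\end{lemma}
\begin{proof}
For a nonempty set $A\ne V$ with $d(A)\le D$, let $\cE_A$ be the event that $G_t[A]$ is connected and no edge leaving $A$ arrives by time $1$. Let $M$ be the number of these events that occur. The left-hand side equals $\E[M]$.

If $\cE_A$ and $\cE_B$ both occur for $A\ne B$, then $A$ and $B$ are disjoint. For disjoint sets, the two events share only the edges between $A$ and $B$, so
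\[
\Pr[\cE_A\cap\cE_B]=\ee^{w(A,B)}\Pr[\cE_A]\Pr[\cE_B].
\]
Hence the pairs with $w(A,B)\le1$ contribute at most $\ee\,\E[M]^2$ to $\E[M^2]$. In any outcome, a set $A$ counted by $M$ has $w(A,B)>1$ for at most $D$ other counted sets $B$. Including the diagonal terms, we get
\[
\E[M^2]\le(1+D)\,\E[M]+\ee\,\E[M]^2.
\]
Since $M>0$ implies that $G_1$ is disconnected, the Cauchy--Schwarz inequality gives $\E[M]^2\le u\,\E[M^2]$. Thus $\E[M]\le(1+D)u+\ee u\,\E[M]$, and $\ee u\le1/2$.
\end{proof}

\begin{lemma}\label{lem:shrink}
Suppose $u\le\bar u\le1/6$. For every $s\in(0,1]$,
\[
\phi(1-s)\le\frac{5\ln(n/\bar u)}s\cdot\bar u^{\,1-\sqrt s}\,n^{\sqrt s}.
\]
\end{lemma}
\begin{proof}
Let $D=\ln(n/\bar u)/s\ge1$ and $U=5D\bar u$. For $t\le1-s$, summing over all proper components $A$ of $G_t$, Lemma~\ref{lem:light} gives
\[
\E\Big[\sum_A\ee^{-(1-t)\min\{d(A),D\}}\Big]\le2(1+D)\bar u+n\,\ee^{-sD}\le U.
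\]
Let $\Lambda_t=\frac12\sum_Ad(A)$ be the weight of the edges between different components. The expected number of terms in the sum is $\phi(t)>0$. Jensen's inequality, applied jointly to the outcome and the component, therefore gives
\[
U\ge\phi(t)\exp\Big(-\frac{2(1-t)\,\E[\Lambda_t]}{\phi(t)}\Big).
\]
Components merge at rate $\Lambda_t$, and each merge lowers the number of proper components by at least one. Hence
\[
\phi'(t)\le-\E[\Lambda_t]\le-\frac{\phi(t)}{2(1-t)}\ln\frac{\phi(t)}U.
\]
This says that $\ln(\phi(t)/U)/\sqrt{1-t}$ is nonincreasing on $[0,1-s]$. As $\phi(0)=n$, we obtain $\phi(1-s)\le U^{1-\sqrt s}n^{\sqrt s}$, which implies the lemma.
\end{proof}

\subsection{Variance of the Estimator}

Let $u_t=\Pr[c_1\ge2\mid G_t]$ and $g(t)=\E[u_t^2]$. Thus $g(t)$ is the probability that two runs of the arrival process both end disconnected, if they agree until time $t$ and are independent afterwards. We need two bounds on $g$. The first is sharper, but it requires the phase transition.

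\begin{lemma}\label{lem:g1}
If $u\le n^{-1/4}$, then $g(t)=O(u^{2-t})$ for all $t\in[0,1]$.
\end{lemma}
\begin{proof}
Take a union bound over one failed cut in each run, and apply H\"older's inequality and~\eqref{eq:basic}:
\begin{align*}
g(t)&\le\sum_{C,C'}\ee^{-(1-t)(w(C)+w(C'))}\,\ee^{-t\,w(C\cup C')}\\
&\le\Big(\sum_{C,C'}\ee^{-w(C)-w(C')}\Big)^{1-t}\Big(\sum_{C,C'}\ee^{-w(C\cup C')}\Big)^t
=z^{2(1-t)}\,\E[N^2]^t.
\end{align*}
Now use Lemma~\ref{lem:phase}.
\end{proof}

The second bound holds for all $u$. It is a form of hypercontractivity for decreasing functions of a Poisson process; compare~\cite{NPY20}.

\begin{lemma}\label{lem:g2}
For all $t\in[0,1]$, we have $g(t)\le u^{2-2t}$.
\end{lemma}
\begin{proof}
The case $t=1$ is trivial, so let $t<1$. When $u_t>0$, define $I_e\in[0,1]$ so that an arrival of $e$ at time $t$ would change $u_t$ to $(1-I_e)u_t$. The process $u_t$ is a bounded martingale. It is a function of the finite-state chain $G_t$ and of $t$, and is smooth in $t$. So its second moment grows by the expected squares of its jumps:
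\begin{equation}\label{eq:gprime}
g'(t)=\E\Big[u_t^2\sum_ew_eI_e^2\Big].
\end{equation}

Fix $G_t$ with $u_t>0$. Let $\omega_e$ be the number of arrivals of $e$ in $(t,1]$, which is Poisson with mean $\nu_e=(1-t)w_e$. A Poisson variable satisfies $\E[\omega_ef(\omega_e)]=\nu_e\E[f(\omega_e+1)]$ for bounded $f$. Hence $\E[\omega_e\mid c_1\ge2]=\nu_e(1-I_e)$. Put
\[
S=\sum_e\nu_eI_e^2,\qquad W=\sum_eI_e(\nu_e-\omega_e).
\]
Then $\E[W\mid c_1\ge2]=S$, and Jensen's inequality gives
\[
u_t\,\ee^S\le\E[\ee^W]=\exp\Big(\sum_e\nu_e\big(I_e-1+\ee^{-I_e}\big)\Big)\le\ee^{S/2}.
\]
Thus $S\le2\ln(1/u_t)$.

Substitute this into~\eqref{eq:gprime}. Applying Jensen's inequality under the measure with density $u_t^2/g(t)$, and using $\E[u_t]=u$, we get
\[
g'(t)\le\frac2{1-t}\,\E\Big[u_t^2\ln\frac1{u_t}\Big]\le\frac2{1-t}\,g(t)\ln\frac u{g(t)}.
\]
So $\ln(u/g(t))/(1-t)^2$ is nondecreasing. Since $g(0)=u^2$, it follows that $g(t)\le u^{1+(1-t)^2}\le u^{2-2t}$.
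\end{proof}

\begin{lemma}\label{lem:variance}
If $\gamma\le u\le16\gamma$, then $\E[X_\gamma^2]=O(L)\,u^2$.
\end{lemma}
\begin{proof}
We first check that
\begin{equation}\label{eq:gj}
g(j/L)=O(2^ju^2)\qquad\text{for }0\le j\le L.
\end{equation}
If $\gamma\ge n^{-1/3}$, Lemma~\ref{lem:g2} gives $g(j/L)\le u^2\gamma^{-2j/L}=2^ju^2$. Otherwise $u\le16n^{-1/3}\le n^{-1/4}$, and Lemma~\ref{lem:g1} gives $g(j/L)=O(u^2\gamma^{-j/L})=O(2^ju^2)$.

Now $\E[X_\gamma^2]$ is the probability that two independent uniform leaves are both disconnected. Suppose that their paths carry equal labels at exactly $j$ depths. Their graphs then share $j$ forests, and all the other forests are independent. The order of the forests does not affect connectivity, so both graphs are disconnected with probability $g(j/L)$.

The lowest common ancestor of the two leaves has depth $i$ with probability at most $2^{-i}$. Below it, the labels agree independently at each depth with probability $1/L$. Given $i$, therefore, $\E[2^j]=2^i(1+1/L)^{L-i}\le\ee\,2^i$. By~\eqref{eq:gj},
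\[
\E[X_\gamma^2]\le\sum_{i=0}^L2^{-i}\cdot O(2^iu^2)=O(L)\,u^2.\qedhere
\]
\end{proof}

\subsection{Running Time of the Algorithm}

\begin{lemma}\label{lem:time}
If $u\le16\gamma$, then after $\tO(m)$ preprocessing time, a sample of $X_\gamma$ takes $\tO(n)$ expected time.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:split} to the weights $w/L$ with $\kappa=4\ln n$. The two-stage simulation then produces each forest $F_{j,a}$ in $\tO(n)$ expected time.

We explore the binary tree from the root. At a node whose graph has $c$ components, we contract these components and store, for each of the $L^2$ forests, a spanning forest of its image. This takes $O(L^2c)$ space and preserves the components of every descendant. The data of the two children can be computed from it in $O(L^2c)$ time by graph search. A node with $c=1$ is not expanded, since all leaves below it are connected. The expected time of the exploration is therefore
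\[
O(L^2)\sum_{j=0}^{L-1}2^j\,\phi(j/L).
\]

If $16\gamma>1/6$, then $L=O(1)$ and this is $O(n)$. Otherwise, apply Lemma~\ref{lem:shrink} with $\bar u=16\gamma$ and $s=1-j/L\ge1/L$. Writing $y=\sqrt s\in(0,1]$, it gives $\phi(j/L)=\tO(\gamma^{1-y}n^y)$, while $2^j=2^{L(1-y^2)}$. If $\gamma\ge n^{-1/3}$, then $2^L=\gamma^{-2}$ and
\[
2^j\gamma^{1-y}n^y=\gamma^{-(1-y)(1+2y)}n^y\le\gamma^{-3(1-y)}n^y\le n.
\]
If $\gamma<n^{-1/3}$, then $2^L=\gamma^{-1}\le16n$ and
\[
2^j\gamma^{1-y}n^y=\gamma^{-y(1-y)}n^y\le(16n)^{1-y}n^y\le16n.
\]
So each of the $L=O(\log n)$ depths costs $\tO(n)$ in expectation.
\end{proof}

Lemmas~\ref{lem:variance} and~\ref{lem:time} together prove Lemma~\ref{lem:contract}.

\section{Conclusion}

We have shown that network unreliability can be approximated in $\tO(m+n\eps^{-2})$ time for arbitrary independent edge failures. For constant $\eps$, this determines the complexity of the problem up to polylogarithmic factors.

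We have not determined the best joint dependence on $n$ and $\eps$. Each sample of our estimator takes $\tO(n)$ time, and we know of no lower bound that requires this. It remains open whether $\tO(m+\eps^{-2})$ time is possible. It would also be interesting to bring the power of $\log n$ close to the one needed for computing a minimum cut.

\appendix

\section{Additional Proofs}

\subsection{Proof of Lemma~\ref{lem:phase}}
\label{app:phase}

We show that the number of components has an exponential tail shortly before time $1$. The remaining time then makes this tail much steeper. Note that $\lambda\ge\frac14\ln n$ by~\eqref{eq:basic}.

Apply Lemma~\ref{lem:shrink} with $\bar u=n^{-1/4}$ and $s=1/36$. It gives $\phi(35/36)\le225\,n^{-1/24}\ln n\le1$, and hence $\phi(t)\le1$ for all $t\ge35/36$. Divide the interval $[35/36,\,71/72]$ into $J=\lceil8\ln n\rceil$ steps of length $h=1/(72J)$. Set $D=16/h=O(\log n)$. Call a proper component $A$ \emph{light} if $d(A)\le D$, and \emph{heavy} otherwise.

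\paragraph{There are few light components.}
Fix $t\in[35/36,1]$, and let $Y_t$ be the number of light components of $G_t$. Then $\E[Y_t]\le1$. Suppose that $Y_t\ge rD$ for an integer $r\ge1$. The total weight between light components is at most $Y_tD/2$. So among $r$ of them chosen uniformly, the expected total weight between the chosen components is at most
\[
\frac{Y_tD}2\cdot\frac{r(r-1)}{Y_t(Y_t-1)}\le r.
\]
Hence there are light components $A_1,\dots,A_r$ with $\sum_{i<j}w(A_i,A_j)\le r$.

For fixed disjoint sets with this property, the probability that all of them are components of $G_t$ is
\[
\ee^{\,t\sum_{i<j}w(A_i,A_j)}\prod_i\Pr[A_i\text{ is a component}]\le\ee^r\prod_i\Pr[A_i\text{ is a component}].
\]
A union bound over unordered families gives $\Pr[Y_t\ge rD]\le\ee^r\,\E[Y_t]^r/r!=O(\ee^{-r})$. Consequently,
\begin{equation}\label{eq:lighttail}
\Pr[Y_t\ge y]=O(\ee^{-y/D})\qquad\text{for all }y\ge0.
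\end{equation}

\paragraph{Heavy components merge.}
Suppose that a step begins with $c\ge2$ components, at least half of which are heavy. Call a component \emph{idle} if no edge leaving it arrives during the step. Any set of at least $c/4$ heavy components is incident to edges of total weight at least $cD/8$ between components. So the probability that at least $c/4$ heavy components are idle is at most $2^c\ee^{-hcD/8}\le\ee^{-c}$. If this does not happen, at least $c/4$ components take part in a merge, and at most $7c/8$ components remain.

Let $K\ge2$. Since $(7/8)^Jn\le1$, the event $c_{71/72}\ge K$ requires a step that begins with $c\ge K$ components and ends with more than $7c/8$. Either that step begins with at least $K/2$ light components, or the unlikely event above occurs. By~\eqref{eq:lighttail},
\[
\Pr[c_{71/72}\ge K]\le O(J)\,\ee^{-K/(2D)}.
\]
After adjusting the constant, this holds for all real $K\ge0$. Integrating the tail gives, for every $k\ge1$,
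\[
\E\binom{c_{71/72}}k\le\frac{\E[c_{71/72}^k]}{k!}\le O(J)\,(2D)^k.
\]

\paragraph{The remaining time.}
Contract the components at time $71/72$. All cuts of the contracted graph have weight at least $\lambda$. Lemma~\ref{lem:lp} therefore gives, for $k\ge2$,
\[
\Pr[c_1\ge k]\le O(J)\,(2D)^k\,\ee^{-k\lambda/144}\le\ee^{-k\lambda/200},
\]
where we used $\lambda\ge\frac14\ln n$ and that $n$ is large. For the same reason, $4\ee^{-\lambda/200}\le\ee^{-\lambda/400}\le\frac12$. Since $N^2\le4^{c_1}\one\{c_1\ge2\}$, we conclude that
\[
\E[N^2]\le4^{400}u+\sum_{k>400}4^k\ee^{-k\lambda/200}\le4^{400}u+2\ee^{-\lambda}=O(u).
\]
The bound on $z$ follows from $N\le N^2$. \qed

\subsection{Proof of Lemma~\ref{lem:lp}}
\label{app:lp}

While there are $j\ge2$ components, merges occur at rate at least $j\lambda/2$. So the time until fewer than $k$ components remain is stochastically dominated by a sum of independent exponential variables with rates $j\lambda/2$, for $j=k,\dots,n$. This sum is distributed as the time until fewer than $k$ of $n$ independent exponential clocks of rate $\lambda/2$ have yet to ring. A given set of $k$ clocks stays silent until time $t$ with probability $\ee^{-k\lambda t/2}$. Take a union bound over these sets. \qed

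\subsection{Proof of Lemma~\ref{lem:split}}
\label{app:split}

A \emph{$k$-strong component} is a maximal vertex set that induces a subgraph whose cuts all have weight at least $k$. For each $k$ these sets partition $V$, and the partition becomes finer as $k$ grows. The \emph{strength} $k_e$ of an edge is the largest $k$ such that both its ends lie in one $k$-strong component. We use the following result.

\begin{lemma}[\cite{BK15}]
In a weighted graph, numbers $0<\tilde k_e\le k_e$ with $\sum_ew_e/\tilde k_e=O(n)$ can be computed in $O(m\log^3n)$ time.
\end{lemma}

Set $w'_e=\min\{1,\kappa/\tilde k_e\}\,w_e$ and $w''=w-w'$. Then $\sum_ew'_e=O(\kappa n)$, and every edge with $w''_e>0$ lies inside a $\kappa$-strong component.

Consider a cut of $G[U]$, where $U$ is a $\kappa$-strong component. Let $k\ge\kappa$ be the largest strength of an edge in this cut. The $k$-strong component containing that edge lies inside $U$ and is split by the cut, so the cut has weight at least $k$ under $w$. Each edge of the cut has $w'_e\ge(\kappa/k)w_e$. Hence the cut has weight at least $\kappa$ under $w'$.

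By Lemma~\ref{lem:lp}, the arrivals at rates $w'$ fail to connect $U$ with probability at most $|U|^2\ee^{-\kappa}$. The event $\cB$ requires this for some $U$, so $\Pr[\cB]\le n^2\ee^{-\kappa}$. \qed

\subsection{Proof of Lemma~\ref{lem:rows}}
\label{app:rows}

We follow~\cite{BLS20}. The cuts $C_T(\{e\})$ are evaluated by Lemma~\ref{lem:range}. For $f\ne e$, an edge $b$ of $G$ belongs to $C_T(\{e,f\})$ exactly when one of $e,f$, but not both, lies on the tree path $P_b$ between the ends of $b$. Using a heavy path decomposition, order the edges of $T$ so that each $P_b$ is a union of $O(\log n)$ intervals.

Let $e$ run through this order, and maintain an array indexed by $f\in T$ in a segment tree. While $e\notin P_b$, edge $b$ contributes $w_b$ to the entries in $P_b$. While $e\in P_b$, it contributes $w_b$ to the entries outside $P_b$. Thus entry $f\ne e$ always equals $w(C_T(\{e,f\}))$, and two range minimum queries give the minimum over $f\ne e$. Each edge $b$ changes state $O(\log n)$ times, and each change takes $O(\log n)$ range additions. The total time is $O(m\log^3n)$. \qed

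\end{document}
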